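# The discontinuous Galerkin method without limiters: convergence in degree one, failure in degree two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does the classical semi-discrete discontinuous Galerkin (DG) method, with no limiter and no added dissipation, converge to the entropy solution of a convex scalar conservation law after shocks form? We prove that it does for piecewise linear elements, with an algebraic rate and without assuming any bound on the numerical solution. We prove that in general it does not for piecewise quadratic elements. For Burgers' equation with the Godunov flux and a slowly moving Riemann shock, the quadratic approximations stay bounded and converge weakly to an explicit function that is not even a weak solution. Both results start from the Active Flux form of DG.

## 1. The problem and the results

Let $u$ be the entropy solution of $u_t+f(u)_x=0$ on $\mathbb R$ with datum $u_0$. Take cells $I_j=(x_{j-1/2},x_{j+1/2})$ of length $h_j\le h\le1$. The DG solution $u_h$ is a polynomial of degree at most $K$ on each cell and satisfies
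$$\int_{I_j}\partial_tu_h\,\varphi-\int_{I_j}f(u_h)\varphi'+\hat f_{j+1/2}\,\varphi(x_{j+1/2})-\hat f_{j-1/2}\,\varphi(x_{j-1/2})=0\qquad(\varphi\in P^K).\tag{1}$$
Here $\hat f_{j+1/2}=\hat f(u^-,u^+)$ is a numerical flux of the two traces at $x_{j+1/2}$. Integrals are exact, and $u_h(0)$ is the $L^2$ projection of $u_0$. We write $y_\pm=\max(\pm y,0)$.

### Previous results

Jiang and Shu [JS] proved that (1) satisfies a cell entropy inequality for $u^2/2$, for every $K$. For strictly convex $f$ one entropy selects the entropy solution [P, DOW], so this identifies any bounded strong limit. It does not give compactness. The convergence theorems I know of for $K\ge1$ and discontinuous solutions obtain compactness by changing the scheme:

- Cockburn and Shu [CS] use a total-variation-bounded limiter.
- Jaffré, Johnson and Szepessy [JJS], Cockburn and Gremaud [CG], and May and Zakerzadeh [MZ] add shock-capturing viscosity.
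- Most recently, Wei and Shu [WS] prove strong convergence for strictly convex $f$. They add a cellwise damping term and assume a uniform $L^\infty$ bound. They note that the dissipation their proof uses is absent from classical DG.

For unmodified DG there are error estimates for smooth solutions, such as [ZS], and Renac's study of stationary discrete shocks [R]. To my knowledge, convergence of (1) past shock formation has been neither proved nor disproved for any $K\ge1$.

### New results

**Theorem 1.** Let $K=1$ and assume:

- $f\in C^2$ and $0<m\le f''\le M$.
- $\hat f$ is locally Lipschitz, $(b-a)(f(s)-\hat f(a,b))\ge0$ for $s$ between $a$ and $b$, and $|\hat f(a,b)-f(a)|\le C(1+|a|+|b|)|a-b|$.
- Each mesh has $\inf_j h_j>0$, and ratios of adjacent cell lengths are uniformly bounded.
- $u_0\in L^\infty$ is constant near $-\infty$ and constant near $+\infty$.

Then for every $T>0$ and every bounded interval $J$,
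$$\int_0^T\!\!\int_J|u_h-u|^2\,dx\,dt\le Ch^\alpha(1+|\log h|),\qquad \alpha=\frac1{48+8M/m}.$$

The Godunov, Engquist–Osher and local Lax–Friedrichs fluxes satisfy these assumptions. The exponent is not optimised.

For the second theorem put $B(s)=(5s^2-3)/2$ on $[-1,1]$. Let $B_h$ be the function equal, on each cell, to $B$ rescaled to that cell.

**Theorem 2.** Let $K=2$, $f(u)=u^2/2$, let $\hat f$ be the Godunov flux, and take the mesh with nodes $h\mathbb Z$. There is $\ell_0>1$ with the following property. Fix $\ell\in(1,\ell_0)$, and let $u_0=\ell$ for $x<0$ and $u_0=-1$ for $x>0$. Then $u_h$ is bounded uniformly in $x,t,h$. For each $t>0$, as $h\to0$, it differs by $O(h|\log h|)$ in $L^1(\mathbb R)$ from
$$\begin{cases}\ell,&x<0,\\ \ell B_h(x),&0<x<s_*t,\\ -1,&x>s_*t,\end{cases}\qquad s_*=\frac{3(\ell^2-1)}{6-4\ell}.$$

The weak limit therefore takes the values $\ell,\,-2\ell/3,\,-1$. It violates the Rankine–Hugoniot condition at $x=0$, and no subsequence converges strongly. The true shock has speed $(\ell-1)/2$, so for $\ell$ near $1$ the numerical front travels about six times too fast.

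Theorem 1 applies to the same data, flux and meshes. Raising the degree from one to two thus destroys convergence.

## 2. The Active Flux form of DG

We use the observation of Barsukow, Klingenberg and Krotsch [BKK, §3.2] that DG is an Active Flux method for a continuous function of one degree higher. Related reconstructions appear in [H, GMP].

Let $F_h$ be the continuous piecewise $P^{K+1}$ function with nodal values $\hat f_{j+1/2}$ such that $F_h-f(u_h)\perp P^{K-1}$ on each cell. In (1) we may replace $f(u_h)$ by $F_h$ and integrate by parts. Since $\partial_xF_h\in P^K$, this gives the pointwise identity
$$\partial_tu_h+\partial_xF_h=0.\tag{2}$$

This has two consequences. First, there is a locally Lipschitz potential $U_h$ with
$$\partial_xU_h=u_h,\qquad \partial_tU_h=-F_h .$$
We prove Theorem 1 by weighting the relative entropy with this potential.

Second, a cell is stationary exactly when $F_h$ is constant on it. For $K=1$, strict convexity rules this out for nonconstant states without jumps. For $K=2$ and Burgers' flux it does not, because
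$$B(\pm1)=1,\qquad B^2-1\perp P^1.$$
Hence $\ell B_h$ is a steady state with the same $F_h$ as the constant $\ell$, but with mean $-2\ell/3$. We prove Theorem 2 by showing that a slow shock leaves this state in every cell it crosses.

## 3. Proof of Theorem 1

Constants are independent of $h$, and $0\le t\le T$.

### 3.1 Entropy and energy

Let $\Theta'=f$ and $\psi(u)=uf(u)-\Theta(u)$. At each node define
$$\Psi=\hat f\,u^--\Theta(u^-),\qquad D=\int_{u^-}^{u^+}(f(s)-\hat f)\,ds\ge0 .$$
Testing (1) with $u_h$ gives the Jiang–Shu identity
$$\frac d{dt}\int_{I_j}\frac{u_h^2}2+\Psi_{j+1/2}-\Psi_{j-1/2}=-D_{j-1/2}.$$
Let $H_h$ be the cell average of $u_h^2/2$, and let $\Psi_h$ be the continuous piecewise linear interpolant of the values $\Psi$. Then
$$\partial_tH_h+\partial_x\Psi_h\le0.\tag{3}$$

Let $\bar u$ be the piecewise linear interpolant of a fixed Lipschitz function that equals $u_0$ outside a compact set. The scheme is a locally Lipschitz ODE for $u_h-\bar u\in L^2$. Testing with $u_h-\bar u$ gives
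$$\frac d{dt}\frac12\|u_h-\bar u\|_2^2+\sum D=\text{const}-\int f(u_h)\bar u_x\le C(1+\|u_h-\bar u\|_2^2).$$
So the solution exists globally, and
$$\|u_h-\bar u\|_2+\int_0^T\sum D\,dt\le C,\qquad h_j\|u_h\|_{L^\infty(I_j)}\le Ch^{1/2}.\tag{4}$$

### 3.2 Interface dissipation controls the slopes

At a node put $d=|u^+-u^-|$ and $G=\max_\pm|\hat f-f(u^\pm)|$. Uniform convexity gives $d^3\le CD$.

For $N=C(1+|u^-|+|u^+|)$ we have $G\le Nd$, and $f$ is $N$-Lipschitz between the traces. Thus $|f-\hat f|\ge G/2$ on a subinterval of length $G/(2N)$. Together these give
$$d^4+G^2\le C(1+|u^-|+|u^+|)D .$$
By (4) and the bound on adjacent mesh ratios,
$$\int_0^T\sum_jh_j\,(d^4+G^2)_{j\pm1/2}\,dt\le Ch^{1/2}.\tag{5}$$

On $I_j$ write $u_h=a+bs$ with $s\in[-1,1]$. Testing with $s$ gives
$$\frac{h_j}3b'=\int_{-1}^1f(a+bs)\,ds-\hat f_{j-1/2}-\hat f_{j+1/2}\le-\frac{2m}3b^2+G_{j-1/2}+G_{j+1/2},$$
where the inequality is the trapezoidal-rule error for a uniformly convex function. Multiplying by $3h_jb^2$ yields
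$$\big(h_j^2b^3/3\big)'+mh_jb^4\le Ch_j\big(G_{j-1/2}^2+G_{j+1/2}^2\big).$$
By (4), $\sum h_j^2|b_j|^3\le Ch^{1/2}$ at all times. Define $\omega=|b_j|+d_{j-1/2}+d_{j+1/2}$ on $I_j$. Summing, integrating and using (5), we obtain
$$\int_0^T\!\!\int_{\mathbb R}\omega^4\le Ch^{1/2}.\tag{6}$$

Set $e_1=F_h-f(u_h)$, $e_2=H_h-u_h^2/2$ and $e_3=\Psi_h-\psi(u_h)$. On a cell, every value of $u_h$ used to build $F_h,H_h,\Psi_h$ lies within $2\omega$ of $u_h(x)$. Hence
$$|e_1|+|e_2|\le C\omega(1+|u_h|+\omega),\qquad |e_3|\le C\omega(1+|u_h|+\omega)^2.\tag{7}$$
In particular $\omega$, $e_1$ and $e_2$ are $O(h^{1/8})$ in $L^1$ on bounded space-time sets.

### 3.3 Convergence of the potential

Let $U_0'=u_0$, and let $f^*$ be the Legendre transform of $f$. We use the following classical facts [D]. The Hopf–Lax function
$$U(x,t)=\min_y\big\{U_0(y)+tf^*((x-y)/t)\big\}$$
is Lipschitz, with $U_x=u$ and $U_t=-f(u)$. The entropy solution satisfies Oleinik's inequality $\partial_xf'(u)\le1/t$.

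Normalise $U_h$ so that $U_h(\cdot,0)=U_0$ at the nodes. Then $|U_h(\cdot,0)-U_0|\le C'h$. By (4) and the local $L^1$ bound on $F_h$,
$$|U_h(x,t)-U_h(y,t)|\le C(|x-y|^{1/2}+|x-y|),\qquad |U_h(x,t)|\le C(1+|x|).\tag{8}$$
We claim that, on bounded sets,
$$|U_h-U|\le Ch^\alpha.\tag{9}$$
Fix $(x_0,t_0)$ in such a set, with $t_0>0$.

**Upper bound.** Let $y$ be a Hopf–Lax minimiser. Then $p=(x_0-y)/t_0$ is bounded. Along almost every line $x=y+\eta+pt$,
$$\frac d{dt}U_h=pu_h-f(u_h)-e_1\le f^*(p)+|e_1|.$$
Integrate in $t$, average over $0<\eta<\varepsilon$, and use (8). This gives
$$(U_h-U)(x_0,t_0)\le C(h+\varepsilon^{1/2}+h^{1/8}/\varepsilon).$$
With $\varepsilon=h^{1/12}$ the right side is at most $Ch^{1/24}\le Ch^\alpha$.

**Lower bound.** We combine the relative entropy of Dafermos and DiPerna (see [D]) with the idea, from [DOW], of testing the entropy inequality with a function of the potential.

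Let $\tau=h^\alpha$ and $t_1=t_0+\tau$. For $t\le t_0$ define
$$\phi(x,t)=U(x_0,t_1)-C'h-(t_1-t)f^*\Big(\frac{x_0-x}{t_1-t}\Big),\qquad v=\phi_x,\qquad z=\phi-U_h .$$
Then $\phi_t=-f(v)$. The function $v$ is a $C^1$ solution of the conservation law, with $|v_x|\le1/(m(t_1-t))$.

The Hopf–Lax formula gives $z(\cdot,0)\le0$. Since $f^*$ grows quadratically, (8) shows that $z_+$ is bounded and supported in a bounded set, uniformly in $h$. On that set $|v|\le C/\tau$.

Put
$$\mathcal H=H_h-vu_h+\tfrac12v^2=\tfrac12(u_h-v)^2+e_2,$$
$$\mathcal Q=\Psi_h-vF_h+\Theta(v)=\int_v^{u_h}(s-v)f'(s)\,ds+e_3-ve_1 .$$
The function $\mathcal Q$ is continuous in $x$. By (2) and (3),
$$\mathcal H_t+\mathcal Q_x\le-v_x\big(F_h-f(v)-f'(v)(u_h-v)\big)\le|v_x|\big(M\mathcal H+M|e_2|+|e_1|\big).$$

Also $z_x=v-u_h$ and $z_t=f(u_h)-f(v)+e_1$. The part of $z_t\mathcal H+z_x\mathcal Q$ that contains no $e_i$ is
$$-(u_h-v)\int_v^{u_h}\Big(s-\frac{u_h+v}2\Big)f'(s)\,ds\le-\frac m{12}(u_h-v)^4 .$$
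By (7), the remaining terms are at most $C\omega(1+|v|+|u_h-v|+\omega)^3$. Young's inequality therefore gives
$$z_t\mathcal H+z_x\mathcal Q\le C(\omega^4+\tau^{-3}\omega)\qquad\text{on }\{z>0\}.$$
This absorption is the reason no $L^\infty$ bound on $u_h$ is needed.

Integrating by parts, we find that $X(t)=\int z_+\mathcal H\,dx$ satisfies
$$X(0)=0,\qquad X'\le\frac{M/m}{t_1-t}X+e(t),\qquad e\ge0,\quad\int_0^{t_0}e\le C\tau^{-3}h^{1/8}.$$
Gronwall's inequality gives $X(t_0)\le C\tau^{-3-M/m}h^{1/8}=C\tau^3$.

The function $e_2$ has mean zero on each cell, and by (4) it is bounded in $L^1_{\rm loc}$ at each time. The oscillation of $z_+$ on a cell is at most $Ch^{1/2}$. Hence $|\int z_+e_2\,dx|\le Ch^{1/2}$, and at time $t_0$ we get $\int z_+z_x^2\,dx\le C\tau^3$. Therefore
$$z_+(x_0,t_0)^{3/2}\le\tfrac32\int z_+^{1/2}|z_x|\,dx\le C\tau^{3/2}.$$
Since $\phi(x_0,t_0)\ge U(x_0,t_0)-C\tau$, this proves (9).

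### 3.4 Strong convergence

With $\Delta=U_h-U$,
$$\frac m2|u_h-u|^2\le f(u_h)-f(u)-f'(u)(u_h-u)=-\Delta_t-f'(u)\Delta_x-e_1 .$$
Multiply by a smooth nonnegative cutoff in $x$ and integrate by parts over $h<t<T$. By Oleinik's inequality and the boundedness of $u$, the local variation of $f'(u(\cdot,t))$ is at most $C(1+1/t)$. So (9) bounds the result by $Ch^\alpha(1+|\log h|)$. By (4), times $t<h$ contribute $O(h)$. ∎

## 4. Proof of Theorem 2

Each cell to the right of the origin will go through the same sequence. It is set in motion by its left neighbour, fills slowly until it is close to $\ell B$, hands the shock to its right neighbour, and then stays trapped near $\ell B$. We prove a lemma for each stage and then use induction on the cells.

### 4.1 The cell equations

Rescale $x$ and $t$ so that $h=2$, and put $\delta=(\ell^2-1)/2$. The Godunov flux is
$$\hat f(u^-,u^+)=\tfrac12\max\{(u^-)_+^2,(u^+)_-^2\}.$$
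On a cell write $u_h=a+bs+c(3s^2-1)/2$. The left and right traces are $a-b+c$ and $a+b+c$. With boundary fluxes $F_L,F_R$, equation (2) reads
$$\begin{aligned}a'&=\tfrac12(F_L-F_R),\\ b'&=\tfrac32\big(a^2+\tfrac13b^2+\tfrac15c^2-F_L-F_R\big),\\ c'&=b(5a+2c)+\tfrac52(F_L-F_R).\end{aligned}\tag{10}$$

**A filling cell.** Suppose $F_L=\frac12+q$ and $F_R=\frac12$. Put $\xi=a+1$, $\zeta=2\xi-\xi^2$ and $\sigma=1-\xi-2c/5$. Then
$$\xi'=\tfrac12q,\qquad b'=\tfrac12b^2+\tfrac32(c^2/5-\zeta)-\tfrac32q,\qquad c'=-5\sigma b+\tfrac52q.\tag{11}$$
Write this vector field as $X+qY$, where $Y=\frac12\partial_\xi-\frac32\partial_b+\frac52\partial_c$. For $\sigma>0$ define
$$E=\tfrac52\sigma^{-1/2}b^2+\Phi,\qquad \Phi(\xi,c)=\frac32\int_0^c\frac{y^2/5-\zeta}{(1-\xi-2y/5)^{3/2}}\,dy .$$
Differentiation shows that $X=\sigma^{3/2}(E_c\partial_b-E_b\partial_c)$. So $X$ preserves $E$ and the area form $\sigma^{-3/2}db\,dc$. Near the origin,
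$$E_\xi=-3c+O_2,\qquad E_b=5b+O_2,\qquad E_c=-3\xi+O_2,\qquad O_2=O(\xi^2+b^2+c^2).\tag{12}$$

**A cell near $\ell B$.** Use coordinates $(r,S,Z)$ defined by
$$a=-\tfrac23\ell-r+\tfrac12Z,\qquad b=3r+S-3Z,\qquad c=\tfrac53\ell-2r+\tfrac52Z .$$
The right trace is $\ell+S$. Write $F_L=\ell^2/2+p$ and $F_R=(\ell+S)^2/2+\lambda$. Then (10) becomes
$$\begin{aligned}r'&=(3r+S-3Z)(-3r+\tfrac52Z),\\ S'&=\tfrac32\ell Z-\tfrac92(\ell S+\lambda)+\tfrac32p+O(r^2+S^2+Z^2),\\ Z'&=-(\ell S+\lambda)+p+O(r^2+S^2+Z^2).\end{aligned}\tag{13}$$

The roots $-\nu_1,-\nu_2$ of $z^2+\frac92z+\frac32$ satisfy $\frac13<\nu_1<1<\nu_2$. Let $k(t)$ be the function with Laplace transform $(z+1)/(z^2+\frac92z+\frac32)$. It is a sum of two decaying exponentials with positive coefficients, so
$$k>0,\qquad \int_0^\infty k=\tfrac23 .$$
The linear part of the $(S,Z)$ system has eigenvalues $-\ell\nu_1,-\ell\nu_2$. In that linear system, the response of $\ell S$ to $p$ is convolution with the probability density $\frac32\ell k(\ell t)$.

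### 4.2 A trapped cell stays trapped

Put
$$P(\theta)=\frac{\sqrt\delta}{\theta+1/(2\delta)} .$$

**Lemma 3.** There is an absolute constant $C_0$ with the following property. Fix $0<c_1\le1/10$ and $C_1$, and let $\delta$ be sufficiently small. Consider (13) in a time variable $\theta\ge\theta_0=3\delta^{-1/2}$, with $\lambda=0$ and $|p|\le P(\theta)$. Suppose that at $\theta_0$
$$c_1\le\theta r\le\tfrac18,\qquad |S|+|Z|\le C_1\delta.\tag{14}$$
Then $|r|+|S|+|Z|\le1/\theta$ for all $\theta\ge\theta_0$, and
$$|F_R-\ell^2/2|\le P(\theta)+C_0\theta^{-2}\qquad(\theta\ge4\delta^{-1/2}).\tag{15}$$

*Proof.* As long as $|S|+|Z|\le\delta^{1/4}/\theta$ and $\theta r\ge c_1/2$, the first equation of (13) gives $8\le(1/r)'\le10$. So the bounds on $\theta r$ in (14) persist.

We have $\theta/(\theta-s)\le1+s$ when $\theta-s\ge1$. Duhamel's formula then gives, with an absolute constant $C$,
$$|S|+|Z|\le C\big(C_1\delta e^{-(\theta-\theta_0)/3}+\sqrt\delta/\theta+\theta^{-2}\big)<\delta^{1/4}/\theta .$$
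By continuity these bounds hold for all $\theta\ge\theta_0$.

Now $F_R-\ell^2/2=\ell S+S^2/2$. For $\theta\ge4\delta^{-1/2}$, the initial data and the quadratic terms contribute at most $C\theta^{-2}$. The contribution of $p$ is a convolution with an exponentially decaying probability density, and
$$P(\theta-s)\le P(\theta)+s(1+s)\theta^{-2}\qquad(0\le s\le\theta-\theta_0).$$
This gives (15). ∎

From now on fix
$$\Lambda=\max(4,2\sqrt{C_0}),\qquad c_1=1/(40+10\Lambda).$$

### 4.3 Handing the shock to the next cell

Given $\rho_0>0$, call a cell *ready* if
$$a=-\tfrac23\ell-\rho_0,\qquad |b|+\big|c-\sqrt{5(1-a^2)}\big|\le\rho_0^2 .$$

Consider two adjacent cells coupled by the Godunov flux. Prescribe the flux $\ell^2/2+p(t)$ at the far left and $1/2$ at the far right. Use $(r,S,Z)$ for the left cell and $(\xi,b,c)$ for the right cell. The mass variable
$$\mu=-r+\tfrac12Z+\xi$$
satisfies $\mu'=(\delta+p)/2$ exactly.

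**Lemma 4.** There are constants $\rho_0\in(0,1/100]$, $\kappa>0$ and $C_1$ such that the following holds for small $\delta$. Suppose $p$ is continuous with $|p|\le3\delta^{3/2}$. Suppose that at time $t_0$ the left cell is ready and the right cell equals $-1$. Let $T$ be the zero of $\mu$, and put $\theta=t-T$.

Then up to $\theta=\Lambda\delta^{-1/2}$ the two cells stay uniformly within $1/10$ of $\ell B$ and $-1$ respectively. Moreover:

1. $\lambda=0$ for $2\le\theta\sqrt\delta\le\Lambda$.
2. Condition (14) holds at $\theta=3\delta^{-1/2}$.
3. At $\theta=\Lambda\delta^{-1/2}$ we have $\sqrt\delta/C_1\le\xi\le C_1\sqrt\delta$, $c>0$ and $E\le-\kappa\xi^{3/2}$.

The flux between the two cells may switch branches many times. The proof controls the total effect of the switches without locating them.

*Proof.* We choose a large number $A$, then $\rho_0$ small depending on $A$, then $\delta\le\rho_0^2$ small. In this proof, **constants written $C$, $\lesssim$ or $\gtrsim$ are independent of $A$, while constants in $O(\cdot)$ may depend on $A$.** Neither kind depends on $\rho_0$ or $\delta$.

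Put $\rho(t)=\max(-\mu,\sqrt\delta)$. Then $\rho(t_0)=\rho_0$, and
$$|\rho'|\le\delta\le\rho^2,\qquad |p|\le3\rho^3,\qquad |\mu|\lesssim\rho,\qquad \rho(t-s)\le(1+s)\rho(t).$$
The last inequality lets us pull powers of $\rho$ out of convolutions with decaying exponentials.

Define $w$ by
$$w''+\tfrac92w'+\tfrac32w=\lambda,\qquad w(t_0)=2\rho_0,\quad w'(t_0)=0 .$$
If $\lambda$ is extended by $3\rho_0$ for $t<t_0$, then $w+w'=k*\lambda$. Define corrected coordinates for the right cell:
$$n=\mu+r-R,\qquad\beta=b+\tfrac32(w+w'),\qquad\gamma=c+15w+\tfrac52w',$$
where
$$R=-3rw'-\tfrac{33}2rw+\tfrac{15}8w^2 .$$
A hat denotes evaluation at $(n,\beta,\gamma)$ in place of $(\xi,b,c)$.

Readiness gives, at $t_0$,
$$(r,S,Z,\lambda,n)=(1,-3,0,3,0)\rho_0+O(\rho_0^2),\qquad\beta=3\rho_0,\quad\gamma=30\rho_0 .$$
So the following bounds hold strictly at $t_0$:
$$c_1\rho\le r\le3\rho,\quad\lambda\le A\rho,\quad\hat E\le A^{3/2}\rho^2,\quad|S|+|Z|\le A^2\rho,\quad|\beta|+|\gamma|\le\rho^{1/4}.\tag{H}$$
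Steps 1–5 show that on any initial time interval where (H) holds, it holds strictly. They also keep the two cells close to $\ell B$ and $-1$. By continuity, (H) then holds throughout.

**Step 1: the left cell.** The left cell has positive right trace, so $\lambda\ge0$. Hence $w+w'\ge0$ and $|w|+|w'|\lesssim A\rho$.

The pair $(-\frac32w-\frac92w',-w')$ solves the linear $(S,Z)$ system with $\ell=1$ and $p=0$. Duhamel's formula gives
$$S=-\tfrac32w-\tfrac92w'+O(\rho^2),\qquad Z=-w'+O(\rho^2).\tag{16}$$
This improves the fourth bound in (H). It also gives
$$q=\delta+\ell S+\tfrac12S^2+\lambda=w''+O(\rho^2),\qquad\xi=n+\tfrac12w'+O(\rho^2),\qquad|n|\lesssim\rho.\tag{17}$$

Substituting (16) in (13),
$$r'=-9r^2+\tfrac92rw-3rw'+\tfrac{15}4ww'+\tfrac{15}4w'^2+O(\rho^3).$$
Using $\frac92w=3\lambda-3w''-\frac{27}2w'$, this becomes
$$(r-R)'=-9r^2+3r\lambda+\tfrac{15}4w'^2+O(\rho^3).\tag{18}$$
With $g=\delta-18r^2$ we obtain
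$$n'=\tfrac12g+3r\lambda+\tfrac{15}4w'^2+O(\rho^3)\ \ge\ -C\rho^2+3c_1\rho\lambda.\tag{19}$$

Let $\Sigma$ be the sum of the two traces at the common interface, and put $W=\gamma-15w-5w'$. The traces are close to $1$ and $-1$, and $\lambda=\frac12(u^--u^+)\Sigma_-$. Therefore
$$\Sigma=W+n-\beta+O(\rho^2),\qquad\tfrac12\Sigma_-\le\lambda\le2\Sigma_-.\tag{20}$$

**Step 2: the right cell.** By (20) and (H), $\gamma_-\le|\beta|+CA\rho$. The formula for $E$ gives
$$\beta^2+\gamma_+^3\lesssim\hat E_++n_+\gamma_++\rho\gamma_-+\gamma_-^3 .$$
Absorbing the last two terms, we get $\beta^2+\gamma_+^3\lesssim A^{3/2}\rho^2+n_+\gamma_+$. Hence
$$-CA\rho\le\gamma\le C\rho^{1/2},\qquad|\beta|\lesssim\rho^{3/4},\tag{21}$$
which improves the last bound in (H).

If $W\le0$ or $\lambda>0$, then $\gamma\le|\beta|+CA\rho$. The same inequality therefore shows
$$|\beta|\lesssim A^{3/4}\rho\quad\text{if any of }\ n\le0,\ \ \gamma\le0,\ \ W\le0,\ \ \lambda>0\ \text{ holds}.\tag{22}$$
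In the last three cases we also have $|\gamma|\lesssim A\rho$ and $\hat E=O(\rho^2)$.

Next we claim
$$(|\beta|+|\gamma|)(|w|+|w'|+\lambda)=O(\rho^2).\tag{23}$$
By (11), (17) and (21), $\beta'=O(\rho)$ and $\gamma'=O(|\beta|+\rho)$. Let $s\ge0$ be the time elapsed since $\lambda$ was last positive; recall that $\lambda(t_0)>0$. Then
$$|\beta|+|\gamma|=O\big(\rho(1+s)^3\big),\qquad |w|+|w'|+\lambda=O\big(\rho(1+s)e^{-s/3}\big),$$
which proves (23).

Inserting (17) and (23) in (11) gives
$$\beta'=\tfrac12\beta^2+\tfrac32(\gamma^2/5-\hat\zeta)+O(\rho^2),\qquad\gamma'=-5\hat\sigma\beta+5\lambda+O(\rho^2).\tag{24}$$
Since $XE=0$, we have $\hat E'=\hat E_\xi\, n'+5\lambda\hat E_c+O(\rho^{11/4})$. By (12), (19) and (23),
$$\hat E'=-\tfrac32g\gamma-15n\lambda+O(\rho^{11/4})\ \le\ C\rho^{5/2}-15n\lambda.\tag{25}$$

**Step 3: the bound on $\lambda$.** We have $W(t_0)=0$. Whenever $W\le0$, (22) and (24) give
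$$W'=-5\hat\sigma\beta+\tfrac{15}2(w+w')+O(\rho^2)\ge-CA^{3/4}\rho+\tfrac{15}2\,k*\lambda .$$
Suppose $W$ first reaches $-A^{7/8}\rho$ at time $t$. Since $k*\lambda\ge0$, for large $A$ we have $t>t_0+1$ and $W\le-\frac34A^{7/8}\rho$ on $[t-1,t]$.

By (20) and (22), $\lambda\ge\frac14A^{7/8}\rho$ on that interval. Positivity of $k$ then gives $W'(t)\gtrsim A^{7/8}\rho$. Since $|\rho'|\le\rho^2$, this contradicts the choice of $t$.

Thus $W>-A^{7/8}\rho$. By (20) and (22), $\lambda\le CA^{7/8}\rho<A\rho$.

**Step 4: the bound on $\hat E$.** A *window* is a time interval of length at most $L=A^{1/2}\rho^{-1/2}$. On a window, $\rho$, $r$ and $n$ vary by $O(\rho^{3/2})$, so we may freeze $\rho$ in estimates.

First we show
$$n>-A^{1/2}\rho^{3/2}.\tag{26}$$
Suppose not. By (19) and $n(t_0)=O(\rho_0^2)$, there is a preceding window of length $\gtrsim L$ on which $n\le-\frac12A^{1/2}\rho^{3/2}$. There $\beta'\ge-3n-O(\rho^2)$, so $\beta$ increases by $\gtrsim A\rho$. This contradicts (22) for large $A$.

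Multiply (19) by $n_-$, integrate and use (26). This gives $\int n_-\lambda\lesssim A\rho^2$ on every window. By (25), on every window $[s,t]$,
$$\hat E(t)-\hat E(s)+15\int_s^tn_+\lambda\le CA\rho^2.\tag{27}$$

Suppose now that $\hat E(t)=A^{3/2}\rho^2$. Since $\hat E(t_0)\lesssim\rho_0^2$, (27) shows that the full window $[t-L,t]$ lies after $t_0$. It also shows that on this window
$$\hat E\ge\tfrac12A^{3/2}\rho^2,\qquad\int n_+\lambda\lesssim A^{3/2}\rho^2.\tag{28}$$
Put $\beta_0=A^{3/4}\rho/4$. On the window we have two facts:

- If $|\beta|\le\beta_0$, then $\hat\Phi\ge A^{3/2}\rho^2/4$. This forces $\gamma>0$, because $|\hat\Phi|\lesssim A\rho^2$ when $\gamma\le0$. Now $\hat\Phi\lesssim\gamma(\gamma^2/5-\hat\zeta)_+$, so (21) and (24) give $\beta'\gtrsim A^{3/2}\rho^{3/2}$.
- If $\beta\le-\beta_0$, then $\gamma'\ge4\beta_0$.

So $\beta$ can cross $[-\beta_0,\beta_0]$ only upwards. By (21), it spends time $\lesssim A^{-3/4}\rho^{-1/2}$ below $\beta_0$. Hence $\beta\ge\beta_0$ on the last two thirds of the window.

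Integrating the equation for $\gamma$ gives $\int\lambda\gtrsim A^{5/4}\rho^{1/2}$ on each of those two thirds. By (19) and (26), $n\gtrsim A^{5/4}\rho^{3/2}$ throughout the last third. Therefore $\int n_+\lambda\gtrsim A^{5/2}\rho^2$, which contradicts (28) for large $A$. This fixes $A$.

**Step 5: the bounds on $r$.** While $\mu\le-\sqrt\delta$, (26) gives $r\ge\rho-O(\rho^{3/2})$. The remaining time is at most $(3+\Lambda)\delta^{-1/2}$, and (18) gives $(r-R)'\ge-10(r-R)^2$. So during that time $1/(r-R)\le(32+10\Lambda)\delta^{-1/2}$. Hence $r>c_1\rho$ throughout.

Consider a window of full length $L$ on which $n\ge c_1\rho/2$. Integrate (25) between the first and last times in the window that belong to the support of $\lambda$. At both times $\hat E=O(\rho^2)$. It follows that $\int\lambda=O(\rho)$ over the window, and hence $\int|w'|=O(\rho)$ and $\int w'^2=O(\rho^2)$. By (18), the change of $r$ over the window is
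$$-9\int r^2+O(\rho^2)=-9r^2L\,\big(1+O(\rho^{1/2})\big).\tag{29}$$

Suppose $r(t)=3\rho(t)$. Since $r-\rho=O(\rho^2)$ at $t_0$, a full window precedes $t$, and $n\ge\rho$ on it. By (29), $r$ decreases on this window by more than $3\delta L$, and so by more than $3\rho$ does. Then $r>3\rho$ at its start, a contradiction. This closes the proof of (H).

For $\theta\ge0$ we have $\rho=\sqrt\delta$ and $n\ge r-R\ge c_1\rho/2$. By (29), $1/r$ increases by $9L(1+O(\rho^{1/2}))$ on each full window. Since $L\ll\delta^{-1/2}$,
$$r\le1/(8\theta)\qquad(\theta\ge\delta^{-1/2}).\tag{30}$$

**Step 6: the switching stops.** For $\theta\ge\delta^{-1/2}=1/\rho$, (30) gives $g\ge\rho^2/2$. By (21) and (24),
$$C\rho^{1/2}\gamma_+\ge\tfrac3{10}\gamma_+^2=\beta'+3n+O(\rho^{3/2}).$$
Thus (25) yields
$$\hat E'\le-C^{-1}\rho^{3/2}(\beta'+3n)+O(\rho^{11/4}).$$
Integrate from $\theta=1/\rho$, using $n\gtrsim\rho$ and (21). We obtain
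$$\hat E\le-C^{-1}\rho^{3/2}\qquad(2\le\theta\rho\le\Lambda).$$

By the sentence following (22), this forces $\lambda=0$ and $\gamma>0$. Since $\hat E\ge-C\rho\gamma$, in fact $\gamma\gtrsim\rho^{1/2}$. This proves assertion 1.

For $\theta\rho\ge3$, $w$ and $w'$ are then exponentially small in $1/\rho$. Assertion 2 follows from (16), (H) and (30). Finally $(\xi,b,c)=(n,\beta,\gamma)+O(\rho^2)$, which gives assertion 3. ∎

From now on $\rho_0$ is fixed.

### 4.4 Filling a cell

For $0<\xi\le\frac13-\rho_0$ let
$$\Omega_\xi=\{(b,c):c\ge0,\ \sigma>0,\ E\le0\}.$$
The function $\Phi$ decreases for $0<c<\sqrt{5\zeta}$. It then increases to $+\infty$ as $\sigma\downarrow0$; this uses $\xi<1/3$. So $\Omega_\xi$ is a compact disc filled by periodic orbits of $X$ around the centre $(0,\sqrt{5\zeta})$.

For small $\xi$, points of $\Omega_\xi$ satisfy $c\le C\sqrt\xi$ and $|b|\le C\xi^{3/4}$. On the union of the discs, $\sigma$ is bounded away from zero.

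**Lemma 5.** There is an absolute constant $N$ with the following property. Fix $\kappa>0$ and let $\delta$ be sufficiently small. Suppose that at some time a solution of (11) satisfies
$$N\delta^{4/5}\le\xi\le\delta^{1/4},\qquad(b,c)\in\Omega_\xi,\qquad E\le-\kappa\xi^{3/2}.$$
Suppose that over the next $2/\delta$ time units, $|q-\delta|\le\delta/2$ and $\int|q-\delta|\le\delta^{1/4}$. Then the cell becomes ready within that time, and until then both its traces lie in $(-1,1)$.

*Proof.* **Small $\xi$.** In $\Omega_\xi$, for $N$ large and $\xi\ge N\delta^{4/5}$ small, (11) and (12) give
$$E'\le-\tfrac34\delta c+C\delta\xi^{3/4},\qquad(b/\sqrt\xi)'\le Cc-2\sqrt\xi,\qquad\delta|b|/\sqrt\xi\le\tfrac14\xi^{3/2}.$$
Choose $0<\kappa'\le\kappa$ small, and then $\xi_1>0$ small, both independent of $\delta$. The quantity
$$E+\kappa'\delta\,b/\sqrt\xi+\tfrac12\kappa'\xi^{3/2}$$
is initially negative, and it is nonincreasing while $\xi\le\xi_1$.

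So $E\le-\kappa'\xi^{3/2}/4$, and the solution stays in $\Omega_\xi$. Since $E\ge-C\xi c$, we get $c\ge\kappa'\sqrt\xi/C$. For $\xi_1$ small this exceeds $|b|$, so both traces lie in $(-1,1)$.

**Averaging.** We use the classical adiabatic-invariant argument. Let $I(\xi,b,c)$ be the area, for the form $\sigma^{-3/2}db\,dc$, enclosed by the $X$-orbit through $(b,c)$. Let $\langle\cdot\rangle$ denote the time average over that orbit.

Take a smooth function $\chi(I)$ that is constant near the centre and vanishes near $\partial\Omega_\xi$. The integral $\iint\chi(I)\sigma^{-3/2}db\,dc=\int\chi(I)\,dI$ is locally independent of $\xi$. Since $Y$ is a constant vector field and $Y\sigma=-3/2$,
$$0=\iint Y\big(\chi(I)\sigma^{-3/2}\big)\,db\,dc=\int\chi'(I)\langle YI\rangle\,dI+\frac94\iint\chi(I)\sigma^{-5/2}\,db\,dc .$$
Letting $\chi$ tend to a step function gives
$$\langle YI\rangle=\frac94\iint_{\text{inside the orbit}}\sigma^{-5/2}\,db\,dc\le C_*I,$$
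where $C_*$ depends only on $\rho_0$.

Fix $\xi_0\in(0,\xi_1)$ and let $I_0$ be the area of $\Omega_{\xi_0}$. The part of the discs with $\xi\ge\xi_0$ and $I\ge I_0$ is a compact family of regular periodic orbits. On it there is a smooth function $G$ with $XG=YI-\langle YI\rangle$. Along the solution, while it lies in this set,
$$(I-\delta G)'=\delta\langle YI\rangle+(q-\delta)YI-\delta q\,YG\le C_*\delta I+C_{\xi_0}(|q-\delta|+\delta^2).$$
We have $I\le I_0$ when $\xi=\xi_0$. Apply Gronwall's inequality on each interval where $I>I_0$. For small $\delta$, it gives $I\le2e^{2C_*}I_0$ as long as the solution stays in the discs.

Now $I_0\to0$ as $\xi_0\to0$, while $C_*$ and $\xi_1$ stay fixed. Choosing $\xi_0$ small therefore keeps the solution in the discs, and as close to their centres as we wish, for $\xi_1\le\xi\le\frac13-\rho_0$.

At the centre both traces equal $a+\sqrt{5(1-a^2)}$. This increases strictly from $-1$ to $1$ as $a$ goes from $-1$ to $-2/3$. Finally, $a'\ge\delta/4$, so $a$ reaches $-2\ell/3-\rho_0$ within time $2/\delta$. ∎

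**Lemma 6.** There is $\kappa>0$ such that, for small $\delta$, the solution of (11) with $q=\delta$ and zero initial data satisfies the initial conditions of Lemma 5 when $\xi=N\delta^{4/5}$. Until then its left trace is at least $-1$ and its right trace is negative.

*Proof.* Put $\varepsilon=\delta^{1/5}$, $\tau=\varepsilon t$, $b=\varepsilon^3\tilde b$ and $c=\varepsilon^2\tilde c$. Then $\xi=\varepsilon^4\tau/2$, and on bounded sets
$$\tilde b_\tau=\tfrac3{10}\tilde c^2-\tfrac32\tau+O(\varepsilon),\qquad\tilde c_\tau=-5\tilde b+O(\varepsilon^2).$$

In the limit system, $\tilde c\sim\frac54\tau^3$ near zero. The function
$$\mathcal E=\tfrac52\tilde b^2+\tfrac1{10}\tilde c^3-\tfrac32\tau\tilde c$$
satisfies $\mathcal E_\tau=-\frac32\tilde c$. Since $\mathcal E\ge0$ wherever $\tilde c=0$, it follows that $\tilde c>0$ and $\mathcal E<0$ for all $\tau>0$. These inequalities also bound the solution on $[0,2N]$.

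We have $E=\varepsilon^6(\mathcal E+o(1))$. Continuous dependence gives the assertions at $\tau=2N$, the bound on the right trace, and the bound on the left trace on any interval $[\tau_0,2N]$ with $\tau_0>0$.

For $\tau\le\tau_0$ we have $|\tilde b|+|\tilde c|\le C\tau$, uniformly in $\varepsilon$. If $\tau_0$ is small, the exact equations (11) then give $b'<0$ and hence $c'>0$. So the left trace $-1+\xi-b+c$ is at least $-1$ there too. ∎

### 4.5 Induction over the cells

Number the cells to the right of the origin $1,2,\dots$, and let $F_i$ be the flux between cells $i$ and $i+1$. We construct a candidate solution and then check that all its fluxes are Godunov fluxes. Take $\kappa$ to be the smaller of the constants in Lemmas 4 and 6. All smallness conditions on $\delta$ will be independent of $i$.

Keep the cells left of the origin equal to $\ell$, and put $F_0=\ell^2/2$. Given $F_{i-1}$, let $T_i$ be the first time with
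$$\int_0^{T_i}(F_{i-1}-\tfrac12)\,dt=2(1-\tfrac23\ell).$$

**Induction hypothesis.** Cell $i$, driven by $F_{i-1}$ on the left and $1/2$ on the right, becomes ready at a time $t_i\in[T_i-\frac1{10\delta},T_i)$. Moreover,
$$|F_{i-1}(t)-\ell^2/2|\le P(t-T_i)\qquad\big(t\ge T_i-\tfrac1{10\delta}\big).\tag{31}$$

For $i=1$ this follows from Lemmas 6 and 5.

**Induction step.** Until $t_i$, put $F_i=1/2$ and keep cell $i+1$ equal to $-1$. From $t_i$ until $T_i+\Lambda\delta^{-1/2}$, evolve cells $i$ and $i+1$ as in Lemma 4. That lemma applies because (31) gives $|p|\le3\delta^{3/2}$, and its time $T$ equals $T_i$ by conservation of mass.

Afterwards let $F_i$ be $f$ of the right trace of cell $i$. By assertions 1 and 2 of Lemma 4, Lemma 3 applies to cell $i$. With $\theta=t-T_i$ it gives
$$|F_i-\ell^2/2|\le P(\theta)+C_0\theta^{-2}\le\delta/2\qquad(\theta\ge\Lambda\delta^{-1/2}).\tag{32}$$
The integral of the middle expression over the next $2/\delta$ time units is $O(\sqrt\delta)$. By assertion 3 of Lemma 4, Lemma 5 applies to cell $i+1$. That cell therefore becomes ready at some time $t_{i+1}$.

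The equation $\xi'=q/2$ gives
$$T_{i+1}-t_{i+1}\le4\rho_0/\delta\le\frac1{10\delta},\qquad\Delta:=T_{i+1}-T_i=\frac{2/3+O(\sqrt\delta)}\delta\ge\frac{3}{5\delta}.$$
If $t\ge T_{i+1}-\frac1{10\delta}$, then $\theta\ge\frac1{2\delta}$. For small $\delta$,
$$P(\theta-\Delta)-P(\theta)\ge\frac{\sqrt\delta\,\Delta}{4\theta^2}\ge\frac{C_0}{\theta^2}.$$
So (32) implies (31) for $i+1$, and the induction closes.

**The fluxes are Godunov fluxes.** Consider the interface between cells $i$ and $i+1$, for $i\ge1$.

- Before $t_i$, the right trace of cell $i$ is below $1$ and cell $i+1$ equals $-1$. The Godunov flux is $1/2$.
- During the hand-over, $F_i$ is the Godunov flux by construction.
- Afterwards, the right trace of cell $i$ exceeds $1$, by (32). The left trace of cell $i+1$ is at least $-1$, by Lemmas 5, 4 and 3 in turn. The Godunov flux is then $f$ of the right trace of cell $i$.

At the origin, the left trace of cell 1 is always at least $-1$, so the flux is $\ell^2/2$.

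The candidate therefore solves (1). On bounded time intervals it differs from the initial data in finitely many cells. By uniqueness for the locally Lipschitz ODE, it is the DG solution. The lemmas bound it uniformly.

**The limit.** Fix $\delta$, and let $j(t)$ be the number of indices $i$ with $T_i+\Lambda\delta^{-1/2}\le t$. By Lemma 3, each cell $1\le i\le j(t)$ is within $C/(t-T_i)$ of $\ell B$. Since the $T_i$ are uniformly separated, these errors sum to $O(\log t)$ as $t\to\infty$. Every cell $i>j(t)+2$ equals $-1$.

Conservation of mass on $x>0$ gives
$$\delta t=2j(t)\,(1-\tfrac23\ell)+O(\log t).$$
The front is therefore at $2j(t)=s_*t+O(\log t)$. Undoing the scaling $(x,t)\mapsto(2x/h,2t/h)$ proves Theorem 2. ∎

## 5. Scope

Theorem 2 shows that conservation, the cell entropy inequality and a uniform $L^\infty$ bound together do not imply convergence of classical DG. In particular, the added damping cannot simply be dropped from the convergence theorem of [WS] when $K=2$. Theorem 1 shows that for $K=1$ and $0<m\le f''\le M$, both the damping and the assumed bound can be dropped.

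Both theorems concern the one-dimensional semi-discrete scheme with exact integration. I do not treat $K\ge3$, or other numerical fluxes when $K=2$, and the proof gives no explicit value of $\ell_0$.
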